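\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cK}{\mathcal K}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\hhat}{{\widehat h}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Dynamical Manin--Mumford in positive characteristic]{The Dynamical Manin--Mumford and Bogomolov Conjectures for $(\bP^1)^n$ in positive characteristic}
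\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Ghioca, Nguyen and Ye on the Dynamical Manin--Mumford and Bogomolov Conjectures for $(\bP^1)^n$ to positive characteristic. The coordinate maps are arbitrary non-isotrivial, non-exceptional rational functions. The proof combines equidistribution with the geometry of Berkovich Julia sets and a study of ramification at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an algebraically closed field, and let $\bG$ be $\bG_a$, $\bG_m$ or an elliptic curve over $F$. A self-map of $\bG$ is \emph{affine} if it is an endomorphism followed by a translation. A rational function $f\in F(z)$ of degree at least $2$ is \emph{exceptional} if $f\circ\pi=\pi\circ\psi$ for an affine map $\psi$ of some $\bG$ and a nonconstant morphism $\pi:\bG\to\bP^1$. Over $\C$ these are the conjugates of power maps, $\pm$Chebyshev polynomials and Latt\`es maps. In characteristic $p$, additive polynomials and their quotients join the list.

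Given an algebraically closed subfield $k\subset F$, the map $f$ is \emph{isotrivial over $k$} if it is conjugate to an element of $k(z)$. A point or a subvariety is \emph{preperiodic} under a self-map if it has finitely many forward images. We write $f^n$ for iterates and $\deg_s$ for separable degrees.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Let $k\subset F$ be algebraically closed fields of any characteristic. Let $f_1,\dots,f_n\in F(z)$ have degrees $d_i\ge2$, and suppose that no $f_i$ is exceptional or isotrivial over $k$. Let $V\subset(\bP^1)^n$ be an irreducible subvariety over $F$ satisfying one of the following:
\begin{enumerate}
\item[(1)] the preperiodic points of $\Phi=(f_1,\dots,f_n)$ on $V$ are Zariski dense in $V$;
\item[(2)] $F=\Kbar$ for the function field $K$ of a curve over $k$, and for each $\eps>0$ the points of $V(\Kbar)$ of canonical height $\sum_i\hhat_{f_i}(x_i)<\eps$ are Zariski dense in $V$.
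\end{enumerate}
Then $V$ is an irreducible component of a set defined by finitely many conditions of the following two kinds:
\begin{enumerate}
\item[(i)] $x_j=a$, where $a$ is preperiodic under $f_j$;
\item[(ii)] $(x_i,x_j)\in C$, where the curve $C$ is preperiodic under $(f_i^{\ell_i},f_j^{\ell_j})$ for some $\ell_i,\ell_j\ge1$ with $d_i^{\ell_i}=d_j^{\ell_j}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{polarized}
If moreover $d_1=\dots=d_n$, then $V$ is preperiodic under $\Phi$.
\end{corollary}

The new case is characteristic $p$, where one may take $k=\overline{\bF}_p$ in (1). The maps may be inseparable, wildly ramified or post-critically finite, and there is no condition on $p$ or on the degrees.

Neither hypothesis on the maps can be dropped. For $f_1=f_2=f_3\in\overline{\bF}_p(z)$, the surface $x_1+x_2=x_3$ satisfies (1). If $f_1=f_2=f_3$ is exceptional, place the origin of $\bG$ at a fixed point of $\psi$; then the image of $\{u_1+u_2=u_3\}\subset\bG^3$ satisfies (1). Neither surface has the form given in the theorem.

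\subsection{Brief history of the problem}

The two conjectures are due to Zhang \cite{Zha06}. For non-exceptional split maps, Ghioca, Nguyen and Ye \cite{GNY19,GNY18} proved the first over $\C$ and the second over $\overline{\mathbb Q}$. A gap in higher dimension was filled by Mavraki, Schmidt and Wilms \cite{MSW}. Mavraki and Schmidt \cite{MS} treated function fields of characteristic $0$. Uniform versions were recently obtained by Ji and Yap \cite{JY} and by DeMarco and Mavraki \cite{DM}, and a relative version appears in \cite{DAO}.

All of these results are in characteristic $0$. In characteristic $p$, Scanlon \cite{Sca} proved the Manin--Mumford statement for Drinfeld modules of generic characteristic, which are exceptional. Carney \cite{Car} showed that two polarized maps with a dense set of common preperiodic points have the same preperiodic points, and Ghioca \cite{Ghi} studied simultaneously preperiodic points in a family of polynomials. We do not address uniformity in characteristic $p$.

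The proofs in characteristic $0$ rest on the rigidity of the canonical measure at one place. The non-archimedean form of this rigidity \cite[Theorem 1.1]{JY} needs residue characteristic $0$ and a positive Lyapunov exponent. Inseparable maps have exponent $-\infty$ at every place. Even with a positive exponent, the measure does not detect additivity: over $\bF_p((t))$ with $p$ odd, both $(z^p-z)/t$ and $(z^p-z)/t+z^2$ have the Haar measure of $\bF_p[[t]]$ as canonical measure. The proof below therefore uses the product formula at several stages.

\subsection{Plan of the paper}

Section~\ref{s:reduction} reduces Theorem~\ref{main} to two statements about curves. Sections~\ref{s:dynamics} and~\ref{s:equi} contain the background and the consequences of equidistribution. The first statement is proved in Section~\ref{s:bounded}, and the second in Sections~\ref{s:julia}--\ref{s:conclusion}.

\section{Reduction to the case of curves}\label{s:reduction}

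\subsection{A first reduction}

\begin{proposition}
It is enough to prove Theorem~\ref{main} and Corollary~\ref{polarized} under hypothesis \textup{(2)}, with $k$ countable.
\end{proposition}

\begin{proof}
Assume (1). The maps, their preperiodic points and $V$ are defined over the algebraic closure of a purely transcendental extension $k(s_1,\dots,s_r)$. Some coordinate $t_i$ of the class of $f_i$ in the moduli space of rational maps \cite{Sil} is transcendental over $k$. For $c=(c_2,\dots,c_r)\in k^{r-1}$, let $k_c$ be the algebraic closure of $k(s_2-c_2s_1,\dots,s_r-c_rs_1)$. If $t_i\in k_c$, the coefficients of the minimal polynomial of $t_i$ over $k(s_1,\dots,s_r)$ are invariant under all translations in the direction $(1,c)$. One coefficient is nonconstant, so this confines $(1,c)$ to a proper subspace. For general $c$, therefore, no $f_i$ is isotrivial over $k_c$, and (2) holds with $K=k_c(s_1)$.

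Hypothesis (2) is witnessed by countably many points, so all the data descend to a countable algebraically closed field of constants.
\end{proof}

From now on $k$ is countable, and all dynamical systems on $\bP^1$ are non-isotrivial of degree at least $2$ unless we say otherwise. We replace $K$ by a finite extension whenever convenient. The word ``Galois'' refers to $\Aut(\Kbar/K)$.

\subsection{The technical results}

Call an irreducible variety \emph{small} if it satisfies (2). By \cite{Bak}, a point is small exactly when it is preperiodic. A \emph{small curve for $(f,g)$} is a small curve in $\bP^1\times\bP^1$ which dominates both factors.

\begin{proposition}\label{slices}
If $V$ is small and $a$ is preperiodic under $f_i$, then every irreducible component of $V\cap\{x_i=a\}$ is small.
\end{proposition}

In particular, one coordinate of a point on a small curve is preperiodic if and only if the other is. Viewing small curves as correspondences, it follows that their transposes and the components of their composites are small.

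\begin{theorem}\label{finiteness}
If $f$ is not exceptional, then for every $g$ there are only finitely many small curves for $(f,g)$ of any given degree.
\end{theorem}

\begin{theorem}\label{curves}
If $f$ and $g$ are not exceptional, then every small curve for $(f,g)$ is preperiodic under $(f^a,g^b)$ for some $a,b\ge1$ with $\deg f^a=\deg g^b$.
\end{theorem}

\subsection{The main results as consequences of the technical ones}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{polarized}]
Regard the $x_i$ as functions on $V$. All coordinate projections of $V$ are small. Suppose that $x_1,\dots,x_r$ is a minimal algebraically dependent set with $r\ge3$, and let $H\subset(\bP^1)^r$ be the projection of $V$. A general fiber of $(x_3,\dots,x_r)$ on $H$ is a union of curves of bounded degree on which $x_1$ and $x_2$ are nonconstant. Over preperiodic points these are small curves for $(f_1,f_2)$, by Proposition~\ref{slices}. Their union is dense in $\bP^1\times\bP^1$, since $x_1,x_2$ are independent. This contradicts Theorem~\ref{finiteness}.

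Choose a transcendence basis among the $x_i$. Each remaining $x_j$ is then either a preperiodic constant or algebraic over a single $x_i$ in the basis. In the second case Theorem~\ref{curves} applies to the image of $(x_i,x_j)$. The resulting conditions define a set of which $V$ is a component. If the degrees are equal, these conditions have finitely many images under the iterates of $\Phi$, and each $\Phi^m(V)$ is a component of the set defined by the $m$-th images. So $V$ is preperiodic.
\end{proof}

\subsection{Strategy of the proof}

For Theorem~\ref{finiteness} we apply equidistribution to products $C\times C$, as in the work of Ullmo \cite{Ull} and Zhang \cite{Zha98}. This shows that small curves move in families of dimension at most one. Hrushovski's group configuration theorem then produces the group $\bG$.

If Theorem~\ref{curves} fails for $C$, then the images of $C$ equidistribute. We deduce that either the canonical measures at a bad place are length measures on segments, or $f$ and $g$ are polynomials. In the second case $(g,g)$ induces a polynomial $g_\infty$ on a weighted line at infinity, and the main step is to prove that $g_\infty$ has bad reduction. (The dynamics at infinity is also central in the work of Dujardin, Favre and Ruggiero \cite{DFR}.) In both cases, fiber products of images of $C$ give infinitely many small curves which cannot equidistribute. This contradicts Theorem~\ref{finiteness}.

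\section{Non-archimedean dynamics}\label{s:dynamics}

\subsection{Berkovich curves}\label{ss:berk}

At a place $w$ of $K$, we write $Y^{\an}$ for the Berkovich space over $\C_w$ of a smooth projective curve $Y$. It is metrizable, as $k$ is countable. A \emph{disc} is an open subset isomorphic to the open unit disc. Segments and finite graphs lie in the complement of the classical points, with its usual metric. The Laplacian is normalized by $\Delta\log|z|=\delta_0-\delta_\infty$.

We use the following standard facts \cite{BR,ABBR,Thu} about a nonconstant morphism $\phi:Y\to Y'$. It is open, and its fibers have at most $\deg_s\phi$ points. Each component of the preimage of a connected open set maps onto that set with a well-defined degree. Images and preimages of finite graphs are finite graphs, on which $\phi$ is piecewise affine with slope equal to the local degree. Now let $Y'=\bP^1$. A disc whose image omits a disc is mapped properly onto a disc, and under such a map the preimage of a subdisc is a union of discs. Finally, by simultaneous semistable reduction there is a finite set $S_\phi\subset\bP^{1,\an}$ such that the preimage of any disc missing $S_\phi$ is a disjoint union of discs.

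\subsection{Canonical measures}

Let $f\in K(z)$ have degree $d$. At each place it has a canonical probability measure $\mu_f$, with continuous potentials, whose support is the Julia set $J_f$ \cite{BR,FRL10}. We have $f^*\mu_f=d\mu_f$. Moreover $d^{-n}(f^n)^*\delta_\zeta\to\mu_f$, unless $\zeta$ is a classical point with finite backward orbit; such points are not in $J_f$.

A place is \emph{bad} if $\mu_f$ has no atoms, or equivalently if $f$ does not have potential good reduction there \cite[Th\'eor\`eme E]{FRL10}. Every non-isotrivial map has a bad place \cite{Bak}. In particular $\deg_s f>1$.

\subsection{Polynomials}\label{ss:poly}

For a monic polynomial $f$, let $G_f=\lim d^{-n}\log^+|f^n|$ and $\cK_f=\{G_f=0\}$. The set $\cK_f$ has capacity $1$ and equilibrium measure $\mu_f$. For rational $s>0$, the set $\{G_f<s\}$ is a finite disjoint union of discs of positive mass, which we call \emph{$s$-discs}. Evaluating $G_f$ at the boundary point of an $s$-disc $B$ gives
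\begin{equation}\label{level}
\sum_{B'}\mu_f(B')\log\diam(B\cup B')=s,
\end{equation}
where $B'$ runs over the $s$-discs. For a polynomial $Q$ with leading coefficient $\ell$, and $r\ge0$, Jensen's formula gives
\begin{equation}\label{jensen}
\int_{\mathbb A^1}\log|Q|\;\Delta\max(G_f,r)\ \ge\ \log|\ell|+r\deg Q.
\end{equation}
At a bad place, the number of $s$-discs tends to infinity as $s\to0$, and for small $s$ all their radii are less than $1$. Indeed, a nested sequence of such discs with radii at least $1$ would give a point of $\cK_f$ of diameter at least $1$, and its Dirac mass would be the equilibrium measure.

\section{Equidistribution of points of small height}\label{s:equi}

\subsection{The equidistribution theorem}

Call an adelic metrized line bundle \emph{nef} if its metric is a uniform limit of metrics given by nef models. Intersection numbers of nef bundles are nonnegative. The following combines Zhang's inequality with the equidistribution theorem over function fields; see \cite{Fab,Gub} and \cite[Theorems 5.3.3 and 5.4.3]{YZ}.

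\begin{theorem}\label{equi}
Let $X$ be a geometrically integral projective variety of dimension $r$ over $K$, and let $\Lbar$ be nef with $L$ ample. Then $\Lbar^{r+1}=0$ if and only if $X(\Kbar)$ contains a generic sequence whose heights tend to $0$. At each place $w$, the Galois orbits of such a sequence equidistribute with respect to $c_1(\Lbar)_w^r/\deg_LX$.
\end{theorem}

This has the following consequence. Let $\nu_j$ be Galois-invariant probability measures on finite sets of preperiodic points of $(\bP^1)^n$. Then, at every place,
\begin{equation}\label{E}
\nu_j(Z)\to0\text{ for all subvarieties }Z\subsetneq(\bP^1)^n\quad\Longrightarrow\quad\nu_j\to\mu_{f_1}\times\dots\times\mu_{f_n}
\end{equation}
on the topological product $(\bP^{1,\an})^n$. Indeed, the limit does not depend on the sequence, so it can be computed using product measures.

On the normalization of a small curve $C$ with coordinates $x,y$, Theorem~\ref{equi} applies to the pullbacks of both canonical bundles. Hence
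\begin{equation}\label{muC}
\mu_C:=x^*\mu_f/\deg x=y^*\mu_g/\deg y
\end{equation}
at every place. In particular $f$ and $g$ have the same bad places.

\subsection{Slices of small varieties}

For related statements over number fields, see \cite{MSW}.

\begin{proof}[Proof of Proposition~\ref{slices}]
We may assume that $x_i$ is nonconstant on $V$. Let $\Lbar_j$ be the pullback to $V$ of $\mathcal O(1)$ with the canonical metric of $f_j$, let $\Lbar=\sum\Lbar_j$, and let $r=\dim V$. Then $0\le\Lbar_i\cdot\Lbar^r\le\Lbar^{r+1}=0$. Apply Theorem~\ref{equi} to a generic small sequence in $V$ and to its $i$-th coordinates. This gives $(x_i)_*c_1(\Lbar)_w^r=\deg_L(V)\mu_{f_i,w}$. Let $s$ be a section of $\mathcal O(1)$ with divisor $a$. The induction formula for heights \cite{CLT}, on $V$ and on $\bP^1$, yields
\[
\Lbar^r\cdot\operatorname{div}(x_i^*s)=\deg_L(V)\sum_w\int\log\|s\|_w\,d\mu_{f_i,w}=\deg_L(V)\,\hhat_{f_i}(a)=0.
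\]
So each component of the divisor has height $0$, and is small.
\end{proof}

\subsection{Sequences of small curves}

A sequence of small curves $C_j$ \emph{equidistributes} at a place if $(x,y)_*\mu_{C_j}\to\mu_f\times\mu_g$ there.

\begin{lemma}\label{sequences}
Consider small curves for $(f,g)$.
\begin{enumerate}
\item[(a)] Take a sequence of Galois-invariant convex combinations of small curves in which the weight of each fixed curve tends to $0$. Then the corresponding combinations of the measures $(x,y)_*\mu_C$ tend to $\mu_f\times\mu_g$ at every place.
\item[(b)] Let $\mathcal S$ be a Galois-stable set of small curves such that $\bigcup_{C\in\mathcal S}C\times C$ is Zariski dense in $(\bP^1)^4$. Then at each place some sequence in $\mathcal S$ equidistributes.
\item[(c)] Along a sequence which equidistributes at a bad place, $\max(\deg_sx,\deg_sy)\to\infty$.
\end{enumerate}
\end{lemma}

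\begin{proof}
Let $\nu_i$ be uniform measures on larger and larger finite Galois-stable sets of preperiodic points of $f$, and let $\nu_i^C=x^*\nu_i/\deg x$. These measures live on preperiodic points, their largest atoms tend to $0$, and $\nu_i^C\to\mu_C$. So (a) follows from \eqref{E} by a diagonal argument.

For (b), choose $C_j\in\mathcal S$ so that each proper subvariety contains only finitely many of the $C_j\times C_j$. Apply \eqref{E} to the average of $\nu_i^C\times\nu_i^C$ over the conjugates $C$ of $C_j$, with $i$ large in terms of $j$. Let $\varphi$ be continuous and put $I=\int\varphi\,d(\mu_f\times\mu_g)$. Then the averages of $\int\varphi\,d\mu_C$ and of its square tend to $I$ and $I^2$, so the variance tends to $0$. Using a countable dense set of functions $\varphi$, we find conjugates of the $C_j$ which equidistribute.

For (c), suppose that both separable degrees are at most $D$. Choose disjoint open sets $U'_0,\dots,U'_D$ meeting $J_g$, with a finite total number $N$ of boundary points. Choose $DN+1$ disjoint connected open sets $U_i$ meeting $J_f$. For a given curve, some $x^{-1}(U_i)$ contains no $y$-preimage of a boundary point. Each of its at most $D$ components then meets at most one $y^{-1}(U'_l)$. So the curve misses one of finitely many fixed boxes $U_i\times U'_l$ of positive measure.
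\end{proof}

\section{Small curves of bounded degree}\label{s:bounded}

In this section we prove Theorem~\ref{finiteness}. We assume that there are infinitely many small curves for $(f,g)$ of some degree, and show that $f$ is exceptional. We work in a large algebraically closed extension of $\Kbar$. Independence and transcendence degree are taken over $\Kbar$.

\subsection{Families have dimension at most one}

Call an irreducible curve \emph{generically small} if it is the generic member of a family over an irreducible $\Kbar$-variety in which the small members are dense. A component of a composite of such curves, defined over independent fields, is again generically small.

\begin{lemma}\label{dimone}
The field of definition of a generically small curve has transcendence degree at most $1$.
\end{lemma}

\begin{proof}
Let $s$ be the tuple of normalized coefficients of the curve $D_s$, and suppose that $s$ is not algebraic. By Lemma~\ref{sequences}(b) and (c), a nonzero polynomial $H$ over $\Kbar$ vanishes on $D_s\times D_s$. A generic point $P$ of $D_s$ is generic in $\bP^1\times\bP^1$ over $\Kbar$. So $H(P,\cdot)=0$ is a curve, and $D_s$ is one of its components. Thus $s$ is algebraic over $P$, and $\operatorname{trdeg}(s)+1=\operatorname{trdeg}(s,P)=2$.
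\end{proof}

\subsection{The group}

By assumption there is a generically small curve $D_s$ with $\operatorname{trdeg}(s)=1$. Take an independent copy $t$ of $s$, a point $y$ generic over $s,t$, and $x,z$ with $(x,y)\in D_s$ and $(z,y)\in D_t$. Let $u$ be the tuple of coefficients of the locus of $(x,z)$ over $\overline{K(s,t)}$. This locus is generically small for $(f,f)$.

Since $s$ and $t$ are algebraic over $(x,y,z)$, the points $x,y,z$ are independent. So $u$ is not algebraic, and $\operatorname{trdeg}(u)=1$ by Lemma~\ref{dimone}. Also $u$ is independent of $s$, as otherwise $z$ would be algebraic over $(x,y)$; likewise it is independent of $t$. Thus $s,t,u,x,y,z$ form a group configuration, with dependent triples $stu$, $sxy$, $tyz$ and $uxz$. Hrushovski's theorem (see \cite[\S2.1]{EH}) gives a connected one-dimensional group $\bG$ over $\Kbar$ and independent generic points $x',u'$ of $\bG$ such that $x'$, $u'$ and $x'+u'$ are interalgebraic with $x$, $u$ and $z$ respectively.

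Let $\Omega=\overline{K(x)}$, and let $\Gamma$ be the group of those $\gamma\in\Aut(\Omega/\Kbar)$ for which $(x,\gamma x)$ lies on a small curve for $(f,f)$.

\begin{lemma}\label{coset}
For $\gamma\in\Gamma$, the locus $Y\subset\bG^2$ of $(x',\gamma x')$ is a coset of a subgroup.
\end{lemma}

\begin{proof}
Extend $(\gamma x,\gamma x')$ to a copy $(\gamma x,\gamma x',u_1,u_1',z_1)$ of $(x,x',u,u',z)$, with $u_1$ independent of $(x,u)$. Over $\overline{K(u,u_1)}$, the locus of $(z,z_1)$ is generically small. So it is defined over an algebraically closed field of transcendence degree at most $1$. By interalgebraicity, so is the locus of $(x'+u',\gamma x'+u_1')$, which is the generic translate of $Y$. Hence $Y$ has a positive-dimensional stabilizer.
\end{proof}

\subsection{The map is exceptional}

Let $\mathcal A$ be the set of nonconstant $a\in\bG(\Omega)$ such that the locus of $(x',a)$ is a coset. By Lemma~\ref{coset} it is stable under $\Gamma$. Define normal subgroups of $\Gamma$ by
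\[
T=\{\gamma:\gamma a-a\in\bG(\Kbar)\text{ for all }a\in\mathcal A\},\qquad N=\{\gamma:\gamma|_{\mathcal A}=\mathrm{id}\}.
\]
Then $T/N$ is abelian, and $T$ contains the stabilizer of $x'$ in $\Gamma$.

Choose $\sigma\in\Gamma$ with $\sigma x=f(x)$, and put $U_n=\Aut(\Omega/\Kbar(f^n(x)))$. These groups increase, and $U_n=\sigma^nU_0\sigma^{-n}$. Since $x$ and $x'$ are interalgebraic, $T\cap U_0$ is open in $U_0$, and $N\cap U_0$ has finite index in $N$. The groups $N\cap U_n$ all have the same index in $N$, so they coincide. It follows that $T\cap U_0$ contains the commutator subgroup of $T\cap U_n$. The quotient $A_n=(T\cap U_n)/(T\cap U_0)$ is abelian of order $[U_n:U_0]=(\deg_sf)^n$.

Let $\Kbar(X)$ be the separable extension of $\Kbar(x)$ corresponding to $T\cap U_0$, with $X$ smooth and projective. Then $\sigma$ induces a map $\psi:X\to X$ with $x\circ\psi=f\circ x$, and the infinite abelian group $A=\bigcup A_n$ acts faithfully on $X$. Conjugation by $\sigma$ shows that each $a\in A_{n+1}$ satisfies $\psi\circ a=a'\circ\psi$ for some $a'\in A_n$.

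The genus of $X$ is at most $1$. If it is $1$, then $\psi$ is affine. If it is $0$, we may choose the coordinate so that $A$ acts by translations of $\bG'=\bG_a$ or $\bG_m$. The finite set $\psi^{-1}(X\setminus\bG')$ is $A$-invariant, so $\psi$ maps $\bG'$ to itself. In additive notation, $\psi(z+a)-\psi(z)$ is independent of $z$ for infinitely many $a$, so again $\psi$ is affine. Thus $f$ is exceptional. \qed

\section{The Julia sets along a non-preperiodic small curve}\label{s:julia}

\subsection{Setting and statement}\label{ss:setting}

For the rest of the paper, $f$ and $g$ are non-exceptional maps of degrees $d$ and $e$, and $C$ is a counterexample to Theorem~\ref{curves}. We replace $C$ by its normalization, defined over $K$, with coordinates $x,y$. Fix a bad place $v$. We work at $v$ unless another place is named.

Fix an integer $j\ge0$, which is $0$ except in Proposition~\ref{badinfinity}. For large $n$, define $m(n)$ by
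\[
x_n=f^n\circ x,\qquad y_n=g^{m(n)}\circ y,\qquad c_n:=\frac{\deg y_n}{\deg x_n}\in[e^j,e^{j+1}).
\]
Let $C_n$ be the image of $(x_n,y_n)$, or its normalization. Let $D_n$ and $D'_n$ be the separable degrees of its two projections.

If $C_n=C_{n'}$ with $n<n'$, then $C_n$ is invariant under $(f^a,g^b)$ for $a=n'-n$ and $b=m(n')-m(n)$. This forces $d^a=e^b$ and makes $C$ preperiodic. So the $C_n$ are distinct, and Lemma~\ref{sequences} gives:
\begin{equation}\label{Cn}
\text{the $C_n$ equidistribute at every place, and }\max(D_n,D'_n)\to\infty.
\end{equation}

\begin{theorem}\label{dichotomy}
One of the following holds.
\begin{enumerate}
\item[(L)] $\mu_f$ and $\mu_g$ are the normalized length measures of segments $I_f$, $I_g$.
\item[(P)] $\mu_f$ and $\mu_g$ charge no segment, and $f,g$ are conjugate to polynomials.
\end{enumerate}
\end{theorem}

By \eqref{muC}, either both measures charge a segment or neither does.

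\subsection{Measures which charge a segment}

We use the theorem of Favre and Rivera-Letelier \cite[Th\'eor\`eme A]{FRL25}, valid in every characteristic. \emph{If $\mu_f$ has no atoms and charges a segment, then there is a segment $I_f\supset J_f$ such that $f^{-1}(I_f)$ is a union of subsegments of $I_f$, each mapped affinely onto $I_f$ with slope at least $2$. If moreover $\mu_f$ is not singular with respect to length, it is the normalized length measure.}

Let $\xi\in J_f$ and $\xi'\in J_g$ lie in the interiors $I_f^\circ$ and $I_g^\circ$. We claim that some affine map from a neighborhood of $\xi$ in $I_f$ onto a neighborhood of $\xi'$ in $I_g$ sends $\xi$ to $\xi'$ and $\mu_f$ to a multiple of $\mu_g$.

All the sets $x_n^{-1}(I_f)$ and $y_n^{-1}(I_g)$ lie in one finite graph in $C^{\an}$. The components of $f^{-n}(I_f^\circ)$ have length $O(2^{-n})$, so those of $x_n^{-1}(I_f^\circ)$ have uniformly small mass. By \eqref{Cn}, we can find points $P_n$ with $(x_n,y_n)(P_n)\to(\xi,\xi')$ such that the component $A_n$ of $x_n^{-1}(I_f^\circ)\cap y_n^{-1}(I_g^\circ)$ containing $P_n$ contains no vertex of the graph. On the arc $A_n$, the maps $x_n$ and $y_n$ are affine, say with local degrees $N$ and $N'$. The map $\sigma_n=y_n\circ x_n^{-1}$ multiplies lengths by $N'/N$ and, by \eqref{muC}, masses by $c_nN/N'$. So
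\[
|\sigma_nE|\,\mu_g(\sigma_nE)=c_n\,|E|\,\mu_f(E)\qquad\text{for intervals }E\subset x_n(A_n).
\]
At each end of $A_n$, one of $x_n,y_n$ reaches an endpoint of its segment. If the slopes of $\sigma_n$ were unbounded, then along a subsequence $x_n(A_n)$ would shrink to $\xi$ while $y_n(A_n)=I_g^\circ$, contrary to this identity. The same applies to $\sigma_n^{-1}$. A limit of the $\sigma_n$ proves the claim.

If $J_f$ had a gap, the claim would make every point of $J_g\cap I_g^\circ$ the endpoint of a gap. This is impossible, as $J_g$ is uncountable. So $J_f$ is an interval, and $\mu_f$ has finite density at one of its interior points. By the claim, $\mu_g$ has finite density at every point of $J_g\cap I_g^\circ$, and so it is absolutely continuous. By symmetry so is $\mu_f$. Thus (L) holds.

\subsection{Concentration at points}

For $z\in(\bP^1)^2(\Kbar)$, let $\rho_n(z)$ be the number of $P\in C(\Kbar)$ with $(x_n,y_n)(P)=z$, divided by $\deg_sx_n$. For a finite set $E\subset\bP^1(\Kbar)$, put $\Sigma_n(E)=\sum_{z\in E\times\bP^1}\rho_n(z)^2$.

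\begin{lemma}\label{atoms}
Suppose that $\log\deg_sg/\log e\le\log\deg_sf/\log d$. If $a$ is not periodic under $f$, then $\liminf_n\Sigma_n(\{a\})=0$.
\end{lemma}

\begin{proof}
The hypothesis gives $D'_n=O(D_n)$, so $D_n\to\infty$. If $C_n$ has $m_z$ branches at $z$, then $\rho_n(z)\le m_z/D_n$. Replacing the coordinates by suitable $p$-power roots gives a birational model of $C_n$ of bidegree $(D_n,D'_n)$. The genus formula then yields $\sum m_z(m_z-1)\le2D_nD'_n$. Hence
\[
\Sigma_n(E)\le2D'_n/D_n+|E|/D_n.
\]
A point has $O((\deg_sf)^{2i})$ preimages under $(f^i,g^{m(n+i)-m(n)})$. By the Cauchy--Schwarz inequality, $\Sigma_{n+i}(\{a\})=O(\Sigma_n(f^{-i}(a)))$, uniformly in $n$ and $i$. The sets $f^{-i}(a)$ are disjoint. So $\limsup_n\sum_{i=1}^l\Sigma_{n+i}(\{a\})$ is bounded independently of $l$, and the lemma follows.
\end{proof}

\subsection{Measures which charge no segment}

For a disc $B$ and one of our measures $\mu$, let $\osc_\mu(B)$ be the oscillation on $B$ of a solution of $\Delta\varphi=\mu$. This is well defined, because harmonic functions on a disc are constant. It is monotone in $B$, and positive exactly when $\mu(B)>0$. If $\phi(B)$ is a disc, then $\osc_{\phi^*\mu}(B)=\osc_\mu(\phi(B))$.

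Call a point an \emph{end} if it lies in discs of arbitrarily small positive oscillation. Endpoints of the convex hull of the Julia set are ends, by continuity of the potentials. The rest of the hull is a countable union of segments. So almost every point is an end.

Fix $d+2$ disjoint discs $E_i$ of positive $\mu_f$-mass and $e+2$ disjoint discs of positive $\mu_g$-mass. Let $\eps_0>0$ be less than all their oscillations. Suppose that $\osc_{\phi^*\mu_f}(B)<\eps_0$. Then $\phi(B)$ can meet $E_i$ only if $\phi(\partial B)\in E_i$; otherwise $B$ would contain a component of $\phi^{-1}(E_i)$, contrary to the maximum principle. Thus $\phi(B)$ is a disc meeting at most one $E_i$. In particular, two discs of oscillation less than $\eps_0$ are nested or disjoint, and $f$ maps ends to ends. The same holds for $g$.

The next proof adapts Benedetto's argument for the existence of a non-repelling fixed point \cite{Ben}.

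\begin{lemma}\label{fixed}
Each of $f$ and $g$ has a classical fixed point which is not an end.
\end{lemma}

\begin{proof}
Otherwise, the classical fixed points of $f$ are covered by at most $d+1$ disjoint discs $B$, each containing one, with $0<\osc(B)<\eps_0/d$. Choose $\infty$ in a disc $E_i$ which meets no $f(B)$. Since $\osc(f(B))=d\osc(B)$, the disc $f(B)$ is strictly larger than $B$. So the sum of the residues of $dz/(z-f(z))$ in $B$ has absolute value at most $\diam B/\diam f(B)<1$. But the sum of all its residues at finite points is $1$.
\end{proof}

The next lemma is a version of the count of inverse branches in \cite{FLM,Lyu}; see also \cite{FRL25}.

\begin{lemma}\label{branches}
There is a disc $B$ with $0<\osc_{\mu_f}(B)<\eps_0/e$ such that, for large $n$, the components of $x_n^{-1}(B)$ which are discs account for at least half of $\deg x_n$.
\end{lemma}

\begin{proof}
By equidistribution of preimages and compactness, there is $l_0$ such that for each $\zeta\in J_f$, some $f^{-l}(\zeta)$ with $l\le l_0$ meets both $E_1$ and $E_2$. Let $B$ be any disc with $0<\osc(B)<\eps_0$. Call a component $B_i$ of $f^{-i}(B)$ \emph{good} if $B_i,f(B_i),\dots,f^i(B_i)$ are discs. A good component cannot meet both $E_1$ and $E_2$. So in each block of $l_0$ steps of its orbit, the degree is less than $d^{l_0}$. Hence $\deg(f^i|B_i)\le A\theta^id^i$, with $A$ and $\theta<1$ independent of $B$.

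Let $S=S_f\cup S_x$, as in Subsection~\ref{ss:berk}. If a good component misses $S$, its preimages under $f$ and $x$ are unions of discs. So the proportion of the degree lost at step $i$ is at most $|S|A\theta^i$, and it is zero if $B$ misses $f^i(S)$. Choose $l$ with $|S|A\sum_{i>l}\theta^i<1/2$, and then choose $B$ missing $f^i(S)$ for all $i\le l$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{dichotomy}]
Order $f$ and $g$ as in Lemma~\ref{atoms}. Suppose that $f$ is not conjugate to a polynomial. Then the fixed point given by Lemma~\ref{fixed} has infinitely many iterated preimages in the disc $B$ of Lemma~\ref{branches}, and none of them is an end. The points with fewer than $\deg_sx_n$ preimages under some $x_n$ lie in finitely many forward orbits, so only finitely many of them are preperiodic. Choose a non-periodic preimage $a\in B$ which avoids them; we may assume that $a$ is defined over $K$.

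The measure $\nu_n=(y_n)_*x_n^*\delta_a/\deg x_n$ is Galois-invariant and lives on preperiodic points. Its atoms are the numbers $\rho_n(a,b)$. By Lemma~\ref{atoms} and \eqref{E}, a subsequence of the $\nu_n$ tends to $\mu_g$.

Choose $\eps>0$ such that no disc containing $a$ has oscillation in $(0,\eps)$. Let $O$ be the union of the discs of $\mu_g$-oscillation in $(0,\eps)$; it is open and has full measure. Let $P\in x_n^{-1}(a)$ lie in a component $\widetilde B$ of $x_n^{-1}(B)$ which is a disc. Then $y_n(\widetilde B)$ is a disc of oscillation $c_n\osc(B)\in[\eps,\eps_0)$. If $y_n(P)$ were in $O$, it would lie in a subdisc of $y_n(\widetilde B)$ of oscillation in $(0,\eps)$. Pulling this back to $\widetilde B$ and applying $x_n$ would contradict the choice of $\eps$. So $\nu_n(O)\le1/2$, a contradiction.

Thus we may take $f$ to be a polynomial. Its finite preperiodic points are ends, since an $s$-disc has oscillation $s$. Take a disc $\widetilde B\subset C^{\an}$ of small positive oscillation which contains no pole of $x$. Each preperiodic point $y(P)$ with $P\in\widetilde B$ is an end, because $x(P)$ is. So the fixed point of $g$ given by Lemma~\ref{fixed} has no iterated preimage in $y(\widetilde B)$. It is therefore totally invariant, and (P) holds.
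\end{proof}

\section{Polynomials}\label{s:poly}

In this section we assume (P), and we take $f$ and $g$ to be monic.

\subsection{Green functions}

Let $Y$ be the normalization of a small curve for $(f,g)$ or $(g,g)$, and let $E\ne0$ be an effective $\mathbb Q$-divisor on $Y$. Consider the functions $\frac1N\log\max(1,|\phi_1|_w,\dots,|\phi_r|_w)$, where the maximum of the polar divisors of the $\phi_i\in K(Y)$ is $NE$. A \emph{Green family with divisor $E$} is a family $u=(u_w)$ which is a uniform limit of such functions, stationary at almost all $w$, and which vanishes at all but finitely many preperiodic points.

\begin{lemma}\label{green}
Any two Green families on $Y$ are proportional.
\end{lemma}

\begin{proof}
A Green family defines a nef metric on $\mathcal O(E)$ for which almost all preperiodic points have height $0$. By Theorem~\ref{equi}, $\Delta u=(\deg E)\mu_Y-\delta_E$ at each place. Scale two families $u,u'$ so that their divisors $E,E'$ have the same degree. Then $u_v-u'_v$ is constant on every disc missing $E+E'$. Since $\mu_Y$ charges no finite graph, some such disc has positive mass, and there $u_v=u'_v=\max(u_v,u'_v)$. But $\max(u,u')$ is a Green family with divisor $\max(E,E')$. Comparing Laplacians on this disc gives $\deg\max(E,E')=\deg E$, so $E=E'$. Each $u_w-u'_w$ is now harmonic on $Y^{\an}$, hence constant, hence zero.
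\end{proof}

In particular, on such a curve $G_g\circ y=(\deg y/\deg x)\,G_f\circ x$, and the two coordinates have proportional polar divisors.

\begin{lemma}\label{fibers}
Take an equidistributing sequence of such curves with $\deg y/\deg x$ bounded, and an $s$-disc $B'$ of $g$. The proportion of the fiber $x^{-1}(\xi)$ on which $y\in B'$, counted with multiplicity, tends to $\mu_g(B')$ uniformly for $\xi\in\cK_f$.
\end{lemma}

\begin{proof}
Let $B$ be a $t$-disc of $f$, with $t$ small. Each component of $x^{-1}(B)$ is mapped by $y$ into a single $s$-disc. So the proportion is constant on $B$, and equals $\mu_Y(x\in B,\,y\in B')/\mu_f(B)$.
\end{proof}

Letting $s\to0$, we see that both $D_n$ and $D'_n$ tend to infinity.

\subsection{The polynomial at infinity}

Write $g(y+b)-g(y)=\sum_{i=1}^eg_i(y)b^i$, and put
\[
\alpha=\alpha_g=\max_{1\le i<e}\frac{\deg g_i}{e-i}.
\]
Then $0<\alpha\le1$: if all the $g_i$ were constant, $g$ would be an affine map of $\bG_a$. Give $y$ weight $1$ and $b$ weight $\alpha$. Let $g_\infty(\beta)$ be the part of $g(y+b)-g(y)$ of top weight $\alpha e$, evaluated at $(y,b)=(1,\beta)$. This polynomial, which may a priori be isotrivial, is monic of degree $e$. By the choice of $\alpha$,
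\begin{equation}\label{q}
g_\infty\text{ vanishes at $0$ to some order }q\text{ with }1\le q<e.
\end{equation}
The same construction applied to $g^i(y+b)-g^i(y)$ gives $g_\infty^i$.

Put $\|y,y'\|=\max(1,|y|^\alpha,|y'-y|)$. Considering whether or not the term $b^e$ dominates, one finds that
\begin{equation}\label{norm}
\log\|g(y),g(y')\|=e\log\|y,y'\|+O(1).
\end{equation}
There is no error term for an absolute value in which $g$ has integral coefficients. So $u(y,y')=\lim e^{-i}\log\|g^i(y),g^i(y')\|$ is a Green family on each small curve for $(g,g)$.

Call such a curve \emph{flat} if $\deg y=\deg y'$ and $|y'-y|\le|y|^\alpha$ in the valuation attached to some pole of $y$. By Lemma~\ref{green}, this inequality then holds at every pole, and
\begin{equation}\label{flat}
u(y,y')=\alpha G_g(y)=\alpha G_g(y')
\end{equation}
on the curve. By \eqref{norm}, flatness passes to images and to components of preimages under $(g,g)$.

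\begin{lemma}\label{Z}
After possibly exchanging $f$ and $g$, there is a constant $M$ with the following property. Each $x_n$ factors as $C\to Z_n\to\bP^1$, with $Z_n\to\bP^1$ separable of degree at most $M$, so that $\Pi_n=C\times_{Z_n}C$ is Galois-stable and $(y,y)$ maps each of its components onto a flat curve.
\end{lemma}

\begin{proof}
Declare two points $P,P'$ of the geometric generic fiber of $x_n$ equivalent if $(y(P),y(P'))$ lies on a flat curve. By the ultrametric inequality this is an equivalence relation. It is invariant under monodromy and under Galois, so it defines $Z_n$. We must bound the number of classes, all of which have the same size. If $\alpha_g=1$ there is only one. So we may assume that $\alpha_f,\alpha_g<1$.

Let $t$ be a uniformizer at a pole of $x$, and work in an algebraic closure of $\Kbar((t))$. The conjugates $t'$ of $t$ over $\Kbar((1/x_n))$ make up a proportion at least $1/\deg x$ of the generic fiber. By \eqref{norm} for $f$, they satisfy $|x(t')-x(t)|\le|x(t)|^{\alpha_f}$.

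The Taylor coefficients of the Laurent series $x$ and $y$ have constant absolute value on the circle $|t'|=|t|$. So there is a radius $r_f$ such that $x$ maps every closed disc of radius $r_f$ in this circle onto a disc of radius $|x(t)|^{\alpha_f}$. Define $r_g$ in the same way, using $y$ and $\alpha_g$, and order $f,g$ so that $r_f\le r_g$. The conjugates $t'$ lie in at most $\deg x$ discs of radius $r_f$, and those in the same disc are equivalent. So $M=(\deg x)^2$ will do.
\end{proof}

\subsection{Bad reduction at infinity}

\begin{proposition}\label{badinfinity}
Some coefficient of $g_\infty$ is not integral at $v$.
\end{proposition}

\begin{proof}
Suppose that all are integral. Then there is a rational $R>0$ such that the inequalities $\log|y|\ge R$ and $|b|>|y|^\alpha$ imply $|g(y)|=|y|^e$ and $|g(y+b)-g(y)|=|b|^e$. By iteration they imply $u(y,y+b)>\alpha G_g(y)$. Enlarge $R$ so that $G_g(y)=R$ is equivalent to $\log|y|=R$. Fix $s_0>0$ and $\delta<1$ such that all $s_0$-discs of $g$ have radius at most $\delta$.

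Regard $\Pi_n$ as a cycle, of degree $N_n$ over the $x_n$-line. On it, put
\[
b=y_n(P')-y_n(P),\qquad G=G_g\circ y_n=c_nG_f\circ x_n,\qquad\psi=\log\max(|b|,\delta).
\]
Away from the poles, $\psi$ is continuous and subharmonic. For $r\ge0$, let $\nu_r$ be the probability measure proportional to $\Delta\max(G,r)$ there. By \eqref{flat} and the choice of $R$, there is a constant $A>0$ depending only on $g$ such that
\begin{equation}\label{psi}
\psi\le\alpha G+A\ \text{ everywhere},\qquad\psi\le\alpha R\ \text{ on }\{G=R\}.
\end{equation}
We shall obtain incompatible bounds for $\int\psi\,d\nu_R$.

\begin{claim}\label{upper}
For a suitable value of the integer $j$ of Subsection~\ref{ss:setting}, we have $\limsup_n\int\psi\,d\nu_R<\alpha R$.
\end{claim}

\begin{proof}
Choose $\eps>0$ and a rational $T_0>R$ with
\[
\log\delta+4\eps(A-\log\delta)\le\tfrac12\log\delta,\qquad\tfrac12\bigl(1-\tfrac R{T_0}\bigr)\log\delta+\tfrac{R}{T_0}A\le\tfrac14\log\delta.
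\]
Choose $l$ with $e^2T_0/d^l\le s_0$. Let $\lambda(t)$ be the $\mu_f$-average of $\log\deg(f|B)$ over the $t$-discs $B$ of $f$. It is nonnegative and nondecreasing in $t$. So we can fix a rational $t\le T_0$ with $l(\lambda(t)-\lambda(0^+))<\eps$. Finally, choose $j$ with $T_0\le e^jt<eT_0$. Then $T=c_nt$ lies in $[T_0,e^2T_0)$.

Call the components of $\{G_f\circ x_n<t\}\subset C^{\an}$ \emph{sheets}, and those of $\{G_f\circ x_n<t/d^l\}$ \emph{subsheets}. The map $y_n$ sends each subsheet into an $s_0$-disc. By the chain rule and the invariance of $\mu_f$, the $\mu_C$-average of $\log\deg(x_n|U)$ over the sheets $U$ is
\[
\lambda_C(t/d^n)+\sum_{i=1}^n\lambda(t/d^i),
\]
where $\lambda_C$ is the analogous monotone function for $x$. The same formula, with $t/d^l$ in place of $t$, holds for subsheets. The difference telescopes, and it is less than $\eps$ for large $n$.

For a subsheet $U'$ of a sheet $U$, let $w(U')=\deg(x_n|U')/\deg(x_n|U)$. We have shown that the average of $-\log w$, and hence of $1-w$, is less than $\eps$. In each sheet, and over each $(t/d^l)$-disc in its image, select a subsheet with maximal $w$. Since $1-\max w_i\le\sum w_i(1-w_i)$ whenever $\sum w_i=1$, the unselected subsheets have total mass less than $\eps$. So the sheets in which they carry a proportion at most $2\eps$ of the mass have total mass at least $1/2$.

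Record two things about each such sheet: its image in $Z_n^{\an}$, and the function which assigns to each $(t/d^l)$-disc the $s_0$-disc receiving the selected subsheet. The number of possible records is bounded independently of $n$. So some union $W$ of such sheets with the same record has mass at least a constant $\theta>0$.

The set $\mathcal W=W\times_{Z_n}W$ is a union of components of $\{G<T\}$. Its $\nu_r$-mass is independent of $r\in[0,T)$, and is at least $\theta^2$. Let $h(r)$ be the $\nu_r$-average of $\psi-\alpha G$ over $\mathcal W$. For a proportion at least $1-4\eps$ of $\nu_0|_{\mathcal W}$, both $P$ and $P'$ lie in selected subsheets, and then $|b|\le\delta$. Hence $h(0)\le\frac12\log\delta$. Next,
\[
\int_{\mathcal W}\psi\,\bigl(\Delta\max(G,r)-\Delta G\bigr)=\int_{\mathcal W}\max(r-G,0)\,\Delta\psi,
\]
so $h$ is convex on $[0,T)$. As $h\le A$, we get $h(R)\le\frac14\log\delta$. With \eqref{psi}, this gives $\int\psi\,d\nu_R\le\alpha R+\frac14\theta^2\log\delta$.
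\end{proof}

Fix this value of $j$. Let $|\cdot|_\infty$ be the absolute value on an algebraic closure of $\Kbar((1/x_n))$.

\begin{claim}\label{spread}
Let $0<\eps<\alpha$. For infinitely many $n$, at most $\eps N_n$ of the $N_n$ branches of $b$ at infinity satisfy $|b|_\infty\le|y_n|_\infty^{\alpha-\eps}$.
\end{claim}

\begin{proof}
All $D_n$ conjugates of $y_n$ over $\Kbar(x_n)$ have the same absolute value. Call two of them \emph{close} if they differ by at most $|y_n|_\infty^{\alpha-\eps}$. If the claim fails, then for all large $n$ some class of close conjugates has proportion at least $\eps'=\eps/M$. The generic fiber of $x_n$ splits into orbits of the local Galois group, one for each pole of $x$. So for some pole, the class contains a proportion at least $\eps'$ of the orbit.

By the pigeonhole principle, for every $i_0$ there are a pole, an integer $i\ge i_0$, and infinitely many pairs $n<n'$ with $m(n')-m(n)=i$, such that this pole serves for both $n$ and $n'$. Work in an algebraic closure of the completion of $\Kbar(C)$ at this pole. Let $\Gamma_n\subset\Gamma_{n'}$ be its automorphism groups over $\Kbar((1/x_n))$ and $\Kbar((1/x_{n'}))$. The stabilizer of the class of $y_n$ in $\Gamma_n$ has index at most $1/\eps'$, and likewise for $n'$. Intersecting these two subgroups, we find $L\ge\eps'^2D_n/\deg x$ distinct conjugates $y'$ of $y_n$ with
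\[
|y'-y_n|_\infty<|y_n|_\infty^\alpha,\qquad|g^i(y')-g^i(y_n)|_\infty\le|y_n|_\infty^{e^i(\alpha-\eps)}.
\]

Write $y'=y_n+\beta y_n^\alpha$. As a polynomial in $\beta$, the quotient $(g^i(y')-g^i(y_n))/y_n^{\alpha e^i}$ is monic and integral, and it reduces to $g_\infty^i$. By \eqref{q}, it has a monic factor $\Psi$ of degree $q^i$ whose cofactor has absolute value $1$ on $|\beta|_\infty<1$. So our $L$ values of $\beta$ satisfy $|\Psi(\beta)|_\infty\le|y_n|_\infty^{-\eps e^i}$. Computing their Vandermonde determinant in the monic basis $\beta^a\Psi^c$, with $0\le a<q^i$, gives
\[
\prod_{\beta\ne\beta'}|\beta-\beta'|_\infty\le|y_n|_\infty^{-\eps e^i(L^2/q^i-3L)}.
\]
Any two conjugates of $y_n$ differ by at most $|y_n|_\infty$. The product of all differences of distinct conjugates has absolute value at least $1$, because a power of it is a nonzero polynomial in $x_n$. Therefore $\eps e^i(L^2/q^i-3L)\le D_n^2$. As $D_n\to\infty$, we obtain $\eps\eps'^4(e/q)^i\le(\deg x)^2$. This is false for large $i_0$.
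\end{proof}

We now use the product formula. Take $n$ as in Claim~\ref{spread}, and let $l\le\eps N_n$ be the number of branches counted there. Let $Q(x_n)$ be the coefficient of $X^l$ in the characteristic polynomial $\prod(X-b)$ of $b$ over $\Kbar(x_n)$. It is a polynomial with Galois-invariant coefficients. Its term coming from the other $N_n-l$ branches dominates at infinity, so
\[
\deg Q\ge(1-\eps)(\alpha-\eps)c_nN_n.
\]
At every place, and for $0<\eta\le1$, we have $|Q|\le\eta^{-l}\prod\max(|b|,\eta)$.

Let $\ell$ be the leading coefficient of $Q$. Outside a fixed finite set $S$ of places, $\cK_g$ is the closed unit disc, and \eqref{jensen} with $r=0$ gives $|\ell|_w\le1$. Fix $s>0$, and let $\eta\le1$ be less than the radii of all $s$-discs of $g$ at the places in $S$. The function $y_n$ takes at least $D_n/M$ values on a generic fiber of $C\to Z_n$, each equally often. So Lemma~\ref{sequences}(a) applies to the cycles $(y_n,y_n)_*\Pi_n$. By \eqref{jensen} and \eqref{level}, for $w\in S$,
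\[
\frac{\log|\ell|_w}{N_n}\le\eps\log\frac1\eta+\int\log\max(|b|_w,\eta)\,d\nu_{0,w}\le\eps\log\frac1\eta+s+o(1).
\]
The product formula turns these bounds into a lower bound for $|\ell|_v$. Applying \eqref{jensen} at $v$ with $r=R/c_n$, we get
\[
\int\psi\,d\nu_R\ge(1-\eps)(\alpha-\eps)R-\eps\log\frac1\delta-|S|\Bigl(\eps\log\frac1\eta+s\Bigr)-o(1).
\]
Let $n\to\infty$, then $\eps\to0$, and then $s\to0$. This contradicts Claim~\ref{upper}.
\end{proof}

\begin{corollary}\label{noequi}
A sequence of flat curves on which $y$ has a bounded number of distinct poles cannot equidistribute at $v$.
\end{corollary}

\begin{proof}
Suppose that it does. Let $H(y,b)$ be the equation of one of the curves, monic of degree $D$ in $b=y'-y$. Let $\|H\|$ be its maximum for $y,y'\in\cK_g$. Factor $H$ in $b$, and apply Lemma~\ref{fibers} and \eqref{level}. This gives $\limsup D^{-1}\log\|H\|\le s$ for every $s>0$.

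By flatness, $H$ has top weight $\alpha D$. Its top part at $y=1$ is a monic polynomial $H_\infty(\beta)$ of degree $D$. The roots of $H_\infty$ are the values of $b/y^\alpha$ at the poles, so it has at most $N$ distinct roots, for some fixed $N$.

Consider $\prod_b(X-H(y,b))=\sum_ra_r(y)X^{e^i-r}$, where $b$ runs over the roots of $g^i(y+b)=g^i(y)$. We have $\deg a_r\le r\alpha D$, and $|a_r|\le\|H\|^r$ on $\cK_g$. By \eqref{jensen}, the coefficient of $y^{r\alpha D}$ in $a_r$ has absolute value at most $\|H\|^r$. These are the coefficients of $\prod_\beta(X-H_\infty(\beta))$, taken over the roots of $g_\infty^i$. So $|H_\infty|\le\|H\|$ on the backward orbit of $0$ under $g_\infty$. This orbit is infinite by \eqref{q}, so the same bound holds on $\cK_{g_\infty}$.

By Proposition~\ref{badinfinity}, the set $\cK_{g_\infty}$ has diameter greater than $1$. Its capacity is $1$, so it is not a disc, and $v$ is bad for $g_\infty$. Fix $s$ such that $g_\infty$ has more than $N$ $s$-discs. One of them contains no root of $H_\infty$, so $|H_\infty|\le\|H\|$ also at its boundary point $\xi$. The capacity of $\cK_{g_\infty}\cup\{\xi\}$ is at least a fixed number $c>1$, as there are finitely many choices of $\xi$. Since $H_\infty$ is monic, $\|H\|\ge c^D$. This is a contradiction.
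\end{proof}

\section{Conclusion of the proof}\label{s:conclusion}

We now treat the cases (L) and (P) together, with $j=0$.

\subsection{Flat curves}

In case (L), call a small curve for $(g,g)$ \emph{flat} if $\deg y=\deg y'$. Lemma~\ref{Z} then holds with $Z_n=\bP^1$ and $M=1$. Where a map has slope $N$, the pullback of length measure has density $N^2$. So by \eqref{muC}, on a flat curve $y$ and $y'$ have equal slopes along the graph $y^{-1}(I_g)$. Being open maps, they turn back along an edge only at endpoints of $I_g$. Each edge is therefore mapped into a \emph{rectangle}, by which we mean a billiard trajectory of slope $\pm1$ in the square $I_g\times I_g$.

For a flat curve $\tau$, define $\kappa(\tau)$ as follows. In case (L), it is the least integer such that, for each Galois conjugate of $\tau$, the image of the graph lies in that many rectangles. In case (P), it is the number of poles of $y$ on the normalization.

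\begin{lemma}\label{kappa}
For each $N$, there are finitely many flat curves with $\kappa\le N$.
\end{lemma}

\begin{proof}
Otherwise their degrees are unbounded, by Theorem~\ref{finiteness}. A fixed nonzero polynomial cannot vanish on $\tau\times\tau$ for irreducible $\tau$ of large degree. So Lemma~\ref{sequences}(b) gives a sequence of these curves which equidistributes at $v$. In case (L) this is impossible, because unions of $N$ rectangles cannot become dense in the square. In case (P) it contradicts Corollary~\ref{noequi}.
\end{proof}

Let $\mathcal F$ be the finite set of flat curves with $\kappa\le2$, and let $M_1$ be the sum of the degrees of their first projections. Fix $\xi\in J_g$. Then
\begin{equation}\label{wide}
\#\{P\in C_n^{\an}:y_n(P)=\xi\}\to\infty,\qquad D_n\to\infty.
\end{equation}
In case (P) this follows from Lemma~\ref{fibers}. In case (L), the slopes of $x_n$ and $y_n$ are comparable, by \eqref{muC}. Lifting paths and using \eqref{Cn}, we see that $x_n(y_n^{-1}(\xi))$ becomes dense in $I_f$. The assertion about $D_n$ follows by symmetry.

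\begin{lemma}\label{simple}
Let $Y_n$ be smooth projective curves whose function fields are generated over $\Kbar$ by elements of $K(C)$. Suppose that $\Kbar(Y_n)$ contains $z_n=g^{i_n}\circ y$, and that the number of points of $Y_n^{\an}$ where $z_n=\xi$ tends to infinity. Let $\tau_n\subset Y_n\times Y_n$ be irreducible curves whose two projections have bounded degree and whose images $\overline\tau_n$ under $(z_n,z_n)$ are flat. Then $\overline\tau_n\in\mathcal F$ for large $n$.
\end{lemma}

\begin{proof}
We pass to normalizations. The genus of $Y_n$ is at most that of $C$, so the genus of $\tau_n$ is bounded, by the Castelnuovo--Severi inequality.

In case (P), the number of poles on $\tau_n$ is bounded, and hence so is $\kappa(\overline\tau_n)$. By Lemma~\ref{kappa} we may assume that $\overline\tau_n=\overline\tau$ is fixed. The separable degree of $\tau_n\to\overline\tau$ tends to infinity. The Riemann--Hurwitz inequality for the curves with their poles removed then gives $\kappa(\overline\tau)\le2$.

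In case (L), the graph of $Y_n$ is the image of the graph of $C$ under an open map. So its number of components and the sum of $\max(\text{valence}-2,0)$ over its points are bounded, and hence so is its number of endpoints. The graph of $\tau_n$ therefore has boundedly many endpoints. As the genus is bounded, this graph is a subgraph of a skeleton with boundedly many edges, each the core of an open annulus. So $\kappa(\overline\tau_n)$ is bounded, and again we may assume that $\overline\tau_n=\overline\tau$.

For large $n$, some edge contains three points over $\xi$ with the same image in $\overline\tau^{\an}$. The open annulus between the two outer points has the same image as its closure. This image is open and closed, so it is all of $\overline\tau^{\an}$. Thus the whole graph of $\overline\tau$ is mapped into one rectangle. The hypotheses are Galois-invariant, so $\kappa(\overline\tau)=1$.
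\end{proof}

\subsection{The final contradiction}

\begin{proof}[Proof of Theorem~\ref{curves}]
Let $C_{n,i}$ be the smooth curve with function field $\Kbar(x_n,g^i\circ y_n)$, and let $\delta_{n,i}$ be the separable degree of $C_n\to C_{n,i}$. Then $\delta_{n,0}=1$ and $\delta_{n,i+1}\le e\,\delta_{n,i}$.

We claim that for large $n$ we have $\delta_{n,i}\le M_1$ for all $i$. Otherwise, for infinitely many $n$ there is an $i$ with $M_1<\delta_{n,i}\le eM_1$. The reduced components of $C_n\times_{C_{n,i}}C_n$ then have projections of degree at most $eM_1$. Their images under $(y_n,y_n)$ are components of $g^i(y)=g^i(y')$, so they are flat. By \eqref{wide} and Lemma~\ref{simple}, these images lie in $\mathcal F$ for large $n$. So $y_n$ takes at most $M_1$ values on a generic fiber of $C_n\to C_{n,i}$. But $x_n$ is constant on this fiber, so $y_n$ separates its $\delta_{n,i}$ points. This proves the claim.

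Now fix a large $n$, and let $i\to\infty$. The cardinality of $g^{-i}(\xi)$ tends to infinity, since $\mu_g$ has no atoms. Apply Lemma~\ref{simple} to the fixed curve $C$, the functions $g^i\circ y_n$, and each component of $\Pi_n$. For large $i$, the function $g^i\circ y_n$ takes at most $M_1$ values on a generic fiber of $C\to Z_n$. So the map $C_{n,i}\to\bP^1$ given by $x_n$ has separable degree at most $MM_1$. With the claim, this gives $D_n\le MM_1^2$ for all large $n$, contrary to \eqref{wide}.
\end{proof}

\end{document}
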